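\documentclass[11pt,letterpaper]{article}
\usepackage{amsfonts, amsmath, amssymb, amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\newcommand{\Bn}{\mathfrak B_n}
\newcommand{\F}{\mathbb F_2}
\newcommand{\Z}{\mathbb Z}

\begin{document}

\title{On the Diophantine problem and the first order theory of free Burnside groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that no algorithm decides whether a finite system of equations has a solution in the free Burnside group $B(m,n)$, where $m\ge 2$ and $n$ is any sufficiently large integer congruent to $2$ modulo $4$. It follows that the positive $\forall\exists$-theory of $B(m,n)$ is undecidable, as is that of the class of all groups of exponent $n$. We also prove that these free Burnside groups are unstable, and we construct a finitely generated virtually free group whose largest quotient of exponent $n$ has undecidable word problem. The proofs combine an elementary argument about involutions with Dehn fillings of hyperbolic groups.
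\end{abstract}

\section{Introduction}

Recall that the {\it Diophantine problem} for a finitely generated group $G$ is to decide whether a given finite system of equations with coefficients in $G$ has a solution in $G$. The absence of solutions is expressed by a universal sentence with constants, so this is the most basic part of the decision problem for the universal theory of $G$ with constants.

Makanin \cite{Mak} solved the Diophantine problem for free groups. His theorem was extended to torsion-free hyperbolic groups by Rips and Sela \cite{RS} and to all hyperbolic groups by Dahmani and Guirardel \cite{DG}. The whole first order theory of a free group is decidable by the work of Kharlampovich and Myasnikov \cite{KM} and stable by the work of Sela \cite{Sel}.

It is natural to ask what happens to these results in the variety $\Bn$ of groups of exponent $n$, i.e., groups satisfying the identity $X^n=1$. We denote by $B(m,n)$ the free group of rank $m$ in $\Bn$. For large $n$ that is odd or divisible by a suitable power of $2$, the word and conjugacy problems in $B(m,n)$ are decidable \cite{Ad,Iva94,Lys}. Equations in Burnside groups of large odd exponent were studied by Coulon and Sela \cite{CS}. In the negative direction, Kharlampovich \cite{Kh} and Olshanskii \cite{Ols19} found groups that are finitely presented in $\Bn$ and have undecidable word problem, and Osin \cite{Osi09} proved that the universal theory of every class of groups containing $\Bn$ is undecidable if $n$ is large, odd and composite. These results rely on specially constructed quotients of $B(m,n)$. Our main theorem shows that undecidability occurs in the free Burnside groups themselves.

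\begin{thm}\label{main}
For every sufficiently large $n\equiv 2\pmod 4$ and every $m\ge 2$, the Diophantine problem for $B(m,n)$ is undecidable. More precisely, there are $d\in\mathbb N$ and $b,c_1,\ldots,c_d\in B(m,n)$ such that no algorithm decides, given a word $u$ in the generators of $B(m,n)$, whether the system
$$
t_1^{-1}bt_1=c_1,\ \ \ldots,\ \ t_d^{-1}bt_d=c_d,\qquad [z_1^{n/2},t_1]\cdots [z_d^{n/2},t_d]=u
$$
in the unknowns $t_1,\ldots,t_d,z_1,\ldots,z_d$ has a solution in $B(m,n)$.
\end{thm}

Further we show that the decidability and stability theorems for free groups also fail in these varieties. By a {\it positive $\forall\exists$-sentence} we mean a sentence of the form $\forall x_1\ldots\forall x_p\,\exists y_1\ldots\exists y_q\,\Phi$, where $\Phi$ is built from equations without constants using conjunctions and disjunctions.

\begin{thm}\label{th}
Let $n\equiv 2\pmod 4$ be sufficiently large and let $m\ge 2$.
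\begin{enumerate}
\item[a)] The positive $\forall\exists$-theory of $B(m,n)$ is undecidable. In particular, so is its first order theory in the language of groups.
\item[b)] The positive $\forall\exists$-theory of $\Bn$ is undecidable.
\item[c)] The first order theory of $B(m,n)$ is unstable.
\end{enumerate}
\end{thm}

Finally we apply the same method to Burnside quotients of hyperbolic groups. As usual, $G^n$ denotes the subgroup of $G$ generated by all $n$th powers.

\begin{thm}\label{vf}
For every sufficiently large $n\equiv 2\pmod 4$, there is a finitely generated virtually free group $G$ such that the word problem in $G/G^n$ is undecidable.
\end{thm}

The structure theory of \cite{Ad,Iva94,Lys} does not cover our exponents, and we need no description of $B(m,n)$. Let $n=2k$, where $k$ is odd. In Section 2 we show that in any group of exponent $n$ one can change given elements by products of involutions so that arbitrarily many conjugates of a given involution commute. This produces inside $B(2,n)$ a module over $B(2,k)$, every finite part of whose structure is realized by conjugations. As a result, membership in finitely generated subgroups of $B(2,k)$ can be expressed by equations in $B(2,n)$. In Section 3 we obtain the subgroup needed for the reduction from a variant of the Rips construction \cite{Rip}. The argument of Section 2 is specific to $n\equiv 2\pmod 4$, and we prove nothing about equations for other exponents.

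\section{Groups of twice odd exponent}

Throughout this section $k\ge 3$ is odd and $n=2k$. We write $g^h=h^{-1}gh$ and $[g,h]=g^{-1}g^h$. Let $F$ be the free group with basis $\{x,y\}$ and let $B=F/F^k=B(2,k)$. We keep the notation $x,y$ for the free generators of $B$ and of $B(2,n)$. For a group $G$, let $I(G)$ denote the normal subgroup generated by all involutions of $G$.

The first lemma is based on the classical dihedral argument of Brauer and Fowler \cite{BF}. Explicit conjugators of the same kind are used in Bray's algorithm \cite{Bra}.

\begin{lem}\label{conj}
Let $U$ and $V$ be finite elementary abelian $2$-subgroups of a group $G\in\Bn$. Then there is $c\in\langle U,V\rangle$ such that $U^c$ centralizes $V$. Moreover, given any finite lists of generators of $U$ and $V$, one can write $c$ as a word in these generators that is computable from the lengths of the lists.
\end{lem}

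\begin{proof}
Let $a^2=b^2=1$ and let $c=(ab)^{(k-1)/2}$. Since $b$ inverts $ab$, we have $b^c=bc^2$ and $ab^c=(ab)^k$. Hence $(ab^c)^2=1$, so $b^c$ commutes with $a$.

Next let $V=\langle a_1,\ldots,a_p\rangle$ and $b^2=1$. Suppose that $b$ commutes with $a_1,\ldots,a_{i-1}$. The element $c=(a_ib)^{(k-1)/2}$ also commutes with them, and therefore $b^c$ commutes with $a_1,\ldots,a_i$. After $p$ steps we obtain an element of $\langle V,b\rangle$ that conjugates $b$ into the centralizer of $V$.

Finally let $U=\langle b_1,\ldots,b_q\rangle$ and suppose that $b_1,\ldots,b_{j-1}$ centralize $V$. We apply the previous paragraph to $b_j$ and $V'=\langle V,b_1,\ldots,b_{j-1}\rangle$. The resulting element $c\in\langle V',b_j\rangle$ commutes with $b_1,\ldots,b_{j-1}$. Thus $b_1^c,\ldots,b_j^c$ centralize $V$. We replace $U$ with $U^c$ and continue, finishing after $q$ steps. No step requires comparing elements of $G$, which proves the last assertion.
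\end{proof}

\begin{prop}\label{mod}
Let $G\in\Bn$ be finitely generated, let $V_0\le G$ be a finite elementary abelian $2$-subgroup, and let $\sigma_0\colon F\to G$ be a homomorphism. Then there exist an elementary abelian $2$-subgroup $E\le G$ containing $V_0$, a right action $(v,g)\mapsto v\cdot g$ of $B$ on $E$ by automorphisms, and homomorphisms $\sigma_1,\sigma_2,\ldots\colon F\to G$ with the following properties. Here $F$ acts on $E$ through $B$.
\begin{enumerate}
\item[(a)] $\sigma_j(w)\in\sigma_0(w)I(G)$ for all $j$ and all $w\in F$.
\item[(b)] For every $v\in E$ and $w\in F$, we have $v\cdot w=v^{\sigma_j(w)}$ for all sufficiently large $j$.
\item[(c)] If $s\in\{x^{\pm1},y^{\pm1}\}$ and both $v$ and $v^{\sigma_0(s)}$ belong to $V_0$, then $v\cdot s=v^{\sigma_0(s)}$.
\item[(d)] There is an algorithm which, given $v\in V_0$ and $w\in F$, outputs a word in the generators of $G$ representing $v\cdot w$.
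\end{enumerate}
\end{prop}

\begin{proof}
Let $s_0,s_1,\ldots$ be the periodic sequence $x,x^{-1},y,y^{-1},x,\ldots$ We construct the homomorphisms $\sigma_j$ together with finite elementary abelian $2$-subgroups $V_0\le V_1\le\ldots$ by induction. Given $\sigma_j$ and $V_j$, let $t=\sigma_j(s_j)$. Lemma \ref{conj} provides $c\in\langle V_j,V_j^t\rangle\le I(G)$ such that $V_j^{tc}$ centralizes $V_j$. We set
$$
\sigma_{j+1}(s_j)=tc,\qquad V_{j+1}=V_jV_j^{tc},
$$
and let $\sigma_{j+1}$ agree with $\sigma_j$ on the other free generator. Clearly (a) holds.

The point of the construction is that it never changes a value that already lies in $V_j$. That is, for every $s\in\{x^{\pm1},y^{\pm1}\}$,
\begin{equation}\label{keep}
v\in V_j\ \ \&\ \ v^{\sigma_j(s)}\in V_j\quad\Longrightarrow\quad v^{\sigma_{j+1}(s)}=v^{\sigma_j(s)}.
\end{equation}
Indeed if $s=s_j$, then $v^t$ belongs to $V_j\cap V_j^t$, which is central in $\langle V_j,V_j^t\rangle$. Hence $v^{tc}=v^t$. The case $s=s_j^{-1}$ follows by exchanging $v$ and $v^{\sigma_j(s)}$, and the remaining cases are trivial.

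Let $v\in V_j$ and let $s$ be a letter. Then $s=s_i$ for some $i\in\{j,\ldots,j+3\}$, and $v^{\sigma_{i+1}(s)}\in V_{i+1}$. By (\ref{keep}), the element $v^{\sigma_l(s)}$ is the same for all $l\ge j+4$ and belongs to $V_{j+4}$. By induction on the length $|w|$ of $w\in F$, the element $v^{\sigma_l(w)}$ is the same for all $l\ge j+4|w|$ and belongs to $V_{j+4|w|}$. We denote it by $v\cdot w$. This defines an action of $F$ on $E=\bigcup_jV_j$ by automorphisms, which satisfies (b) and (c). For $v\in V_0$ we have $v\cdot w=v^{\sigma_{4|w|}(w)}$, so (d) follows from the last assertion of Lemma \ref{conj}.

It remains to show that $F^k$ acts trivially. Let $v\in E$ and $w\in F$. Take $j$ so large that $v\cdot w^k=v^e$, where $e=\sigma_j(w)^k$. Since $e^2=1$, we have $(ve)^2=vv^e\in E$ and hence $(ve)^4=1$. As $n$ is not divisible by $4$, this implies $(ve)^2=1$. Thus $v^e=v$.
\end{proof}

To see that the module $E$ is large enough, we map it to known modules. Let $M$ be a right $\F[B]$-module. The semidirect product $M\rtimes B$ belongs to $\Bn$, and all its involutions and all its $k$th powers lie in $M$.

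\begin{lem}\label{equiv}
In the notation of Proposition \ref{mod}, let $\pi\colon G\to M\rtimes B$ be a homomorphism such that $\pi\sigma_0(x)\in Mx$ and $\pi\sigma_0(y)\in My$. Then $\pi(E)\le M$ and $\pi(v\cdot g)=\pi(v)g$ for all $v\in E$ and $g\in B$, where $\pi(v)g$ refers to the module structure of $M$.
\end{lem}

\begin{proof}
We have $\pi(E)\le\pi(I(G))\le M$. By (a), the image of $\pi\sigma_j(w)$ in $B$ is the natural image of $w$ for every $j$. Since $M$ is abelian, the lemma follows from (b).
\end{proof}

We now apply Proposition \ref{mod} to $G=B(2,n)$, the natural homomorphism $\sigma_0$, and $V_0=\langle a\rangle$, where $a=x^k$. Let $b=a(a\cdot y)\in E$. Let also $B_0$ be the kernel of the homomorphism $B\to\Z/k\Z$ sending $x$ to $1$ and $y$ to $0$. Given $g,h_1,\ldots,h_d\in B$, we consider the system
\begin{equation}\label{sys}
b^{t_i}=b\cdot h_i\quad(i=1,\ldots,d),\qquad [z_1^k,t_1]\cdots[z_d^k,t_d]=a(a\cdot g)
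\end{equation}
in the unknowns $t_i,z_i$. Its coefficients are elements of $E\le B(2,n)$.

\begin{thm}\label{red}
Let $g,h_1,\ldots,h_d\in B_0$. Then the system (\ref{sys}) has a solution in $B(2,n)$ if and only if $g$ belongs to the subgroup $S=\langle h_1,\ldots,h_d\rangle$ of $B$.
\end{thm}

\begin{proof}
Suppose that $g\in S$. The elements $\prod_{i=1}^df_i(f_i\cdot h_i)$, where $f_i\in E$, form a subgroup $D$ of $E$. Consider the set of all $h\in B$ such that $v(v\cdot h)\in D$ for every $v\in E$. It contains $h_1,\ldots,h_d$, and it is closed under multiplication since
$$
v(v\cdot hh')=v(v\cdot h)\,v'(v'\cdot h'),\qquad\text{where } v'=v\cdot h.
$$
As $B$ is a torsion group, this set contains $S$. Thus $a(a\cdot g)=\prod_if_i(f_i\cdot h_i)$ for some $f_i\in E$. Let $w_i\in F$ represent $h_i$. By part (b) of Proposition \ref{mod}, for large $j$ the elements $t_i=\sigma_j(w_i)$ satisfy $b^{t_i}=b\cdot h_i$ and $f_i^{t_i}=f_i\cdot h_i$ for all $i$. Since $f_i^k=f_i=f_i^{-1}$, these elements together with $z_i=f_i$ solve (\ref{sys}).

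To prove the converse, let $M$ be the permutation module over $\F$ whose basis is the set of right cosets of $\langle x\rangle$ in $B$. Let $\delta\in M$ be the coset $\langle x\rangle$. We define $\pi\colon B(2,n)\to M\rtimes B$ by sending $x$ to the product of the commuting elements $\delta\in M$ and $x\in B$, and $y$ to $y$. Then $\pi(a)=\delta$ as $k$ is odd. Writing $M$ additively, we obtain from Lemma \ref{equiv} that
$$
\pi(b)=\delta+\delta y,\qquad \pi(b\cdot h_i)=(\delta+\delta y)h_i,\qquad \pi(a(a\cdot g))=\delta+\delta g.
$$
Suppose that $t_i,z_i$ form a solution of (\ref{sys}), and let $\bar t_i$ be the image of $\pi(t_i)$ in $B$. Then $\bar t_ih_i^{-1}$ preserves the two-element set $\{\delta,\delta y\}$. Having odd order, it fixes both elements and so lies in $\langle x\rangle\cap\langle x\rangle^y$. This intersection is trivial, as one sees by mapping $B$ onto the Heisenberg group over $\Z/k\Z$, which has exponent $k$. Hence $\bar t_i=h_i$. The last equation of (\ref{sys}) now gives
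$$
\delta+\delta g=\sum_{i=1}^d(\mu_i+\mu_ih_i),\qquad\text{where }\mu_i=\pi(z_i)^k\in M.
$$
On the right hand side, the coefficients of the basis elements from the orbit $\delta S$ sum to zero. Therefore $\delta g\in\delta S$, i.e., $g\in\langle x\rangle S$. Since $g\in B_0$, $S\le B_0$, and $\langle x\rangle\cap B_0=\{1\}$, we conclude that $g\in S$.
\end{proof}

The proof shows that (\ref{sys}) is solvable in $B(2,n)$ if and only if its image is solvable in $M\rtimes B$. For large $k$ the latter group has decidable word problem. Thus the undecidability obtained below does not depend on any difficulty of the word problem in $B(2,n)$.

\section{Hyperbolic groups}

In view of Theorem \ref{red}, we need the following fact about odd exponents.

\begin{prop}\label{memb}
For every sufficiently large odd $k$, there are finitely generated subgroups $S\lhd L\le B_0$ such that the word problem in $L/S$ is undecidable.
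\end{prop}

A version of the Rips construction for Burnside varieties was given by Coulon and Gruber \cite[Theorem 2.11]{CG}. It produces quotients of free Burnside groups, whereas we need subgroups. We therefore start with an ordinary Rips group and label the edges of a finite cover of its presentation complex so that the boundary of every $2$-cell reads a $k$th power.

We will use three known results. The first one is a form of Dehn's algorithm for Burnside groups, a sharper version of which is the main theorem of \cite{Cou}. As noted there, the form below also follows from \cite[Lemma 5.5]{Ols82}, where the lower bound on the exponent does not depend on the rank.

\begin{thm}[Olshanskii, Coulon]\label{dehn}
For every sufficiently large odd $k$ and every $r$, any reduced word that represents $1$ in $B(r,k)$ can be transformed into the empty word by finitely many moves of the following kind: a reduced word $W_1U^jW_2$, where $j\ge3$, is replaced with the freely reduced form of $W_1U^{j-k}W_2$.
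\end{thm}

The second result is obtained in the proof of \cite[Theorem 2.4]{Osi09} for composite $k$. One takes a group $A=B(m,k)/R$ with undecidable word problem, where $R$ is the normal closure of a finite set, and embeds $B(m,k)$ in a finitely presented group $G$ by the theorem of Olshanskii, Sapir \cite[Theorem 1.3]{OS} and Ivanov \cite{Iva05}. That theorem says that $B(m,k)$ also embeds in $G/G^k$ and has the congruence extension property in both $G$ and $G/G^k$. Hence one can take $P$ to be the quotient of $G$ by the normal closure of $R$. A group $A$ as above exists for all large odd $k$ by \cite[Corollary 1.4]{Ols19}.

\begin{thm}\label{P}
For every sufficiently large odd $k$, there is a finitely presented group $P$ with a finitely generated subgroup $A$ such that the word problem in $A$ is undecidable and the natural map $A\to P/P^k$ is injective.
\end{thm}

Recall that subgroups $H_1,\ldots,H_s$ of a group $\Gamma$ form a {\it malnormal collection} if $H_i^g\cap H_j\ne\{1\}$ implies $i=j$ and $g\in H_i$. The third result combines Agol's theorem \cite{Ago}, Wise's malnormal special quotient theorem \cite{Wis} (see also \cite{AGM}), and the Dehn filling theorem of Osin \cite[Theorem 1.1]{Osi07} and Groves, Manning \cite{GM}. The filling theorem applies because $\Gamma$ is hyperbolic relative to $H_1,\ldots,H_s$ by \cite[Theorem 7.11]{Bow}.

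\begin{thm}\label{fill}
Let $\Gamma$ be a hyperbolic group acting properly and cocompactly on a {\rm CAT(0)} cube complex. Let $H_1,\ldots,H_s$ be a malnormal collection of quasiconvex subgroups and let $\Phi\subseteq\Gamma\setminus\{1\}$ be finite. Then there are normal subgroups of finite index $R_i\lhd H_i$, disjoint from $\Phi$, whose normal closure $R$ in $\Gamma$ has the following properties: $R\cap H_i=R_i$ for all $i$, and $\Gamma/R$ is residually finite.
\end{thm}

From now on $k$ is a sufficiently large odd integer.

\begin{lem}\label{rips}
For every finitely presented group $P$, there are a group $\Gamma$ and a finitely generated subgroup $N\lhd\Gamma$ with $\Gamma/N\cong P$ such that $\Gamma$ has a finite presentation with the following properties. All relators are positive words of length $4k$, and no word of length $2$ has more than one occurrence in the relators, regarded as cyclic words.
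\end{lem}

\begin{proof}
We choose a finite presentation $P=\langle\mathcal Z\mid\mathcal R\rangle$ whose relators are nonempty positive words of length at most $3$, such that for every $z\in\mathcal Z$ there is $\bar z\in\mathcal Z$ with $z\bar z\in\mathcal R$. We add letters $a_1,\ldots,a_J$ and a letter $z^*$ for every $z\in\mathcal Z$. Consider the words
\begin{equation}\label{words}
b\,zz^*\,b,\qquad b\,za_jz^*\,b,\qquad b\,z_1\,b\,\cdots\,b\,z_l\,b,
\end{equation}
where $z\in\mathcal Z$, $1\le j\le J$, and $z_1\cdots z_l\in\mathcal R$. Here every occurrence of $b$ stands for its own new letter, which we call a $b$-letter. We add all $b$-letters to this list as words of length $1$. The relators of $\Gamma$ are obtained by appending to each word on the list a positive word in $a_1,\ldots,a_J$ so as to reach length $4k$.

The subwords of length $2$ in (\ref{words}) are pairwise distinct, and each of them contains a letter $z$ or $z^*$. All other subwords of length $2$ in the cyclic relators consist of an appended letter and either a $b$-letter or another appended letter. The total number of letters to be appended is at most $CJ$, where $C$ does not depend on $J$. We choose them one at a time, always among those $a_j$ that have so far been appended at most $2C$ times. There are at least $J/2$ such letters. Each already known neighbor of the current position has boundedly many occurrences as a $b$-letter or an appended letter. So the number of choices that would repeat a subword of length $2$ is bounded independently of $J$, and the process can be completed if $J$ is large.

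Let $N=\langle a_1,\ldots,a_J\rangle\le\Gamma$. It contains all $b$-letters, and hence $zz^*$ and $za_jz^*$. Thus $zNz^{-1}\le N$ for all $z\in\mathcal Z$. We also have $zb\bar z\in N$ for some $b$-letter $b$. Therefore $z^{-1}\in b\bar zN$ and $z^{-1}Nz\le N$. As $z^*\in z^{-1}N$, the subgroup $N$ is normal. Clearly $\Gamma/N\cong P$.
\end{proof}

This presentation satisfies the condition $C'(1/6)$, so $\Gamma$ is hyperbolic. Let $Y$ be the presentation complex and $\widetilde Y$ its universal cover. We divide every $2$-cell into $4k$ unit squares by joining its center to the midpoints of its sides. The joining segments are called {\it spokes}. The link of the vertex of $Y$ is a bipartite graph without multiple edges. The link of a midpoint is a complete bipartite graph, and the link of a center is a cycle of length $4k$. Hence $\widetilde Y$ is a CAT(0) square complex. We refer to \cite{BH} for the facts about CAT(0) spaces used below. Vertices, edges, and $2$-cells of a cover of $Y$ always refer to the original cell structure.

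To a cover $X$ of $Y$ we associate a bipartite graph. Its vertices are the edges of $X$ and the pairs $(C,i)$, where $C$ is a $2$-cell of $X$ and $i\in\Z/4\Z$. We number the sides of $C$ cyclically, and for the $j$th side we join the corresponding edge of $X$ to $(C,j\bmod 4)$. The connected components of this graph are called {\it walls} of $X$. A wall maps to $X$, its vertices going to midpoints and centers and its edges going to spokes. Walls of $X$ cover walls of $Y$.

\begin{lem}\label{walls}
The walls of $\widetilde Y$ are trees. If $T_1,\ldots,T_s$ represent their $\Gamma$-orbits, then the stabilizers $H_1,\ldots,H_s$ of these walls form a malnormal collection of quasiconvex subgroups.
\end{lem}

\begin{proof}
Two adjacent edges of a wall are mapped to spokes whose distance in the link of their common point is $\pi$ at a midpoint and at least $2\pi$ at a center. Hence reduced paths in walls are mapped to geodesics, and walls are trees embedded in $\widetilde Y$ as convex subsets. The quotient $T_i/H_i$ is a wall of $Y$ and so is finite. Thus $H_i$ is quasiconvex.

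Suppose that $g\ne1$ stabilizes two different walls. Since $\Gamma$ acts freely, $g$ has an axis in each of them. These axes are distinct, as different walls have no common spokes. Hence they bound a flat strip of positive width. At a center lying on one of the axes, the two directions of the axis are then at distance at most $\pi$ in the link. This is a contradiction.
\end{proof}

We next collapse the walls. Let $X$ be a cover of $Y$. We cut each square along the diagonal joining two midpoints into an {\it inner} triangle, which contains a center, and an {\it outer} triangle, which contains a vertex of $X$. The inner triangles of a $2$-cell form a polygon with a rotation of order $k$. Let $\widehat X$ be obtained from $X$ by identifying the points of each such polygon under this rotation.

Thus $\widehat X$ is a complex of right isosceles triangles. Its vertices are the vertices of $X$, the centers, and one vertex for each wall, which is the common image of all midpoints in that wall. Its edges are the half-edges of $X$ together with four spokes and four diagonals for each $2$-cell. Each diagonal is the hypotenuse of $k$ outer triangles, all of which come from the same $2$-cell.

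\begin{lem}\label{cover}
There is a finite connected cover $X$ of $Y$ with the following properties.
\begin{enumerate}
\item[(a)] Every wall of $X$ has girth at least $8$.
\item[(b)] The universal cover of $\widehat X$ is {\rm CAT(0)}, and every closed path of at most $4$ edges in $\widehat X$ lifts to a closed path in it.
\end{enumerate}
\end{lem}

\begin{proof}
The nontrivial elements of $H_i$ that move some vertex of $T_i$ by less than $8$ form finitely many conjugacy classes in $H_i$. Let $\Phi$ consist of representatives of these classes for all $i$. Let $R_i$ and $R$ be given by Theorem \ref{fill} and let $Z=\widetilde Y/R$. Every wall of $Z$ is isomorphic to some $T_i/R_i$, so it is finite and has girth at least $8$.

Let us verify the link condition for $\widehat Z$. At the vertices of $Z$ the links have not changed. The link of a center is a cycle of four edges of length $\pi/2$. The link of the vertex corresponding to a wall $T$ has edges of length $\pi/4$. It consists of two copies of $T$, formed by the outer triangles that precede and follow the relevant sides of $2$-cells, and of a path of two edges between the two copies of each vertex $(C,i)$, formed by inner triangles. A simple cycle in one copy of $T$ has at least $8$ edges. Any other simple cycle contains at least two connecting paths and at least two edges in each copy of $T$. So it also has at least $8$ edges, and its length is at least $2\pi$.

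Further we claim that $\widehat Z$ is simply connected. For a wall $T$ of $Z$, the composition $T\to Z\to\widehat Z$ factors through a star with one edge for each vertex $(C,i)$ of $T$. Thus every path in $T$ between two midpoints is mapped to a null-homotopic loop. Any edge loop in $\widehat Z$ can be lifted to $Z$ edge by edge, and the gaps can be filled with such paths. Hence $\pi_1(Z)\to\pi_1(\widehat Z)$ is surjective. On the other hand, $\pi_1(Z)=R$ is generated by loops that are freely homotopic into walls, and these loops have trivial images. This proves the claim.

Therefore $\widehat Z$ is a locally finite CAT(0) complex, on which $\Gamma/R$ acts properly and cocompactly. As $\Gamma/R$ is residually finite, it has a normal subgroup $K/R$ of finite index whose nontrivial elements move every point of $\widehat Z$ by more than $10$. Let $X=\widetilde Y/K$. Then $\widehat X$ is the quotient of $\widehat Z$ by $K/R$, which gives (b). No nontrivial element of $K/R$ stabilizes a wall of $Z$. Hence walls of $Z$ are mapped isomorphically to walls of $X$, which gives (a).
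\end{proof}

We fix such a cover $X$ and let $K=\pi_1(X)\le\Gamma$. Let $r$ be the number of walls of $X$. We regard the walls as the free generators of $B(r,k)$ and label every positively oriented edge of $X$ by the wall containing it. A labeled graph is called {\it folded} if distinct oriented edges with the same origin have distinct labels.

\begin{lem}\label{per}
The $1$-skeleton of $X$ is folded, and the boundary label of every $2$-cell has the form $Q^k$, where $Q$ consists of four distinct letters. If a reduced word $U^3$ labels a path starting at a vertex $o$, then $U^k$ labels a loop at $o$, and this loop is either null-homotopic or the $k$th power of a loop.
\end{lem}

\begin{proof}
Edges of a CAT(0) $2$-complex are geodesics, so two distinct edges cannot have the same endpoints. By Lemma \ref{cover} (b) the same is true in $\widehat X$. Hence distinct half-edges at a vertex of $X$ lead to distinct walls, and so do the four spokes at a center of $\widehat X$. This proves the first assertion.

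Let $p$ and $p'$ be distinct paths in $X$ with the same reduced label of length at least $2$. We claim that $p$ runs along the boundary of a single $2$-cell, possibly going around it several times. Since the graph is folded, corresponding vertices of $p$ and $p'$ are distinct, and so are corresponding edges.

Let $e,f$ be consecutive edges of $p$ meeting at a vertex $v$, and let $e',f',v'$ be the corresponding parts of $p'$. Let $T$ be the wall containing $e,e'$ and $T'$ the wall containing $f,f'$. Four half-edges form a closed path in $\widehat X$ with the vertices $T,v,T',v'$. We lift it to a closed path in the universal cover and keep the same notation. There are two possibilities at $v$. If the two half-edges make an angle of at least $\pi$, then they form the geodesic from $T$ to $T'$. Otherwise they are the legs of an outer triangle, and the geodesic is its hypotenuse. The same alternative holds at $v'$. As geodesics are unique and $v\ne v'$, the second possibility occurs at both vertices, with the same hypotenuse. Thus $ef$ and $e'f'$ are corners of one $2$-cell $C$, and both $f$ and $f'$ are adjacent in $T'$ to the same vertex $(C,i)$.

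If $p$ continues with an edge $g$, we similarly obtain a $2$-cell $C'$ with the corner $fg$, and a vertex $(C',i')$ of $T'$ adjacent to both $f$ and $f'$. Since $T'$ has no cycles of length $4$, we have $(C,i)=(C',i')$. Since it has no cycles of length $2$, the corners $ef$ and $fg$ involve the same side of $C$. Hence they are consecutive corners of $C$, and the claim follows.

Now consider a path labeled by $U^3$ and starting at $o$. If its initial subpath labeled by $U$ is closed, we take the $k$th power of this loop. Otherwise the two subpaths labeled by $U^2$ start at different vertices. By the claim, the first of them runs along the boundary of a $2$-cell with label $Q^k$. As the letters of $Q$ are distinct, $U$ is a power of a cyclic shift of $Q^{\pm1}$. Therefore $U^k$ labels a path that starts at $o$ and goes around this $2$-cell a whole number of times.
\end{proof}

Since $2$-cells are labeled by $k$th powers, reading labels defines a homomorphism $\lambda\colon K\to B(r,k)$.

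\begin{lem}\label{ker}
The kernel of $\lambda$ is $K^k$.
\end{lem}

\begin{proof}
Obviously $K^k\le{\rm Ker}(\lambda)$. Let $X'$ be the regular cover of $X$ corresponding to $K^k$. Its $1$-skeleton is folded. By Lemma \ref{per}, if a reduced word $U^3$ can be read from a vertex of $X'$, then $U^k$ labels a loop at this vertex.

We represent an element of ${\rm Ker}(\lambda)$ by a reduced loop in $X$ and lift it to a path in $X'$. The label of this path is a reduced word that is trivial in $B(r,k)$. Whenever a path in $X'$ has a reduced label $W_1U^jW_2$ with $j\ge3$, we can insert a loop labeled by $U^{-k}$ after $W_1$ and then remove all backtracking. As the graph is folded, the new path is labeled by the reduced form of $W_1U^{j-k}W_2$. It has the same endpoints as the old one. By Theorem \ref{dehn}, finitely many such steps lead to a path of length $0$. Hence the lifted path is closed, and our element belongs to $K^k$.
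\end{proof}

\begin{proof}[Proof of Proposition \ref{memb}]
Let $A\le P$ be given by Theorem \ref{P}, and let $\Gamma$, $N$, $K$, and $\lambda$ be constructed from $P$ as above. We set $L=\lambda(K)$ and $S=\lambda(N\cap K)$. Both groups are finitely generated since $K$ has finite index in $\Gamma$. Let $P_1$ be the image of $K$ in $P$. By Lemma \ref{ker},
$$
L/S\cong K/K^k(N\cap K)\cong P_1/P_1^k.
$$
The subgroup $A\cap P_1$ has finite index in $A$, so it is finitely generated and has undecidable word problem. It embeds in $P_1/P_1^k$ because $P_1^k\le P^k$. Thus the word problem in $L/S$ is undecidable.

It remains to embed $B(r,k)$ in $B_0$. The group $B$ contains a free Burnside group of exponent $k$ and infinite rank (see, e.g., \cite[Theorem 2.2]{Son}). Among its free generators we can find $e_0,\ldots,e_r$ with the same image in $B/B_0$. The elements $e_1e_0^{-1},\ldots,e_re_0^{-1}$ lie in $B_0$ and freely generate a copy of $B(r,k)$.
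\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $n=2k$, and let $S=\langle h_1,\ldots,h_d\rangle$ and $L$ be as in Proposition \ref{memb}. We use the elements $a$ and $b$ from Section 2 and set $c_i=b\cdot h_i$. Given a word in the generators of $L$ representing an element $g$, part (d) of Proposition \ref{mod} allows us to compute a word $u$ in $x,y$ representing $a(a\cdot g)\in B(2,n)$. For this $u$, the system in Theorem \ref{main} is (\ref{sys}). Since $B(2,n)$ is a retract of $B(m,n)$, the system is solvable in $B(m,n)$ if and only if it is solvable in $B(2,n)$. By Theorem \ref{red} this happens if and only if $g\in S$. An algorithm deciding solvability would therefore solve the word problem in $L/S$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th}]
a), b) We keep the notation of the previous proof. We write the coefficients of (\ref{sys}) as words in $x,y$ and regard $x$ and $y$ as variables. Let $\Sigma(g)$ be the conjunction of the resulting equations, and let
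$$
\Psi(g)=\forall x\,\forall y\,\exists t_1\ldots\exists t_d\,\exists z_1\ldots\exists z_d\ \Sigma(g).
$$
If $g\in S$, then (\ref{sys}) has a solution in $B(2,n)$. Every pair of elements of a group from $\Bn$ is the image of $(x,y)$ under a homomorphism from $B(2,n)$, so $\Psi(g)$ holds in all groups from $\Bn$. If $g\in L\setminus S$, then $\Psi(g)$ fails in $B(m,n)$. As $\Psi(g)$ is computable from a word representing $g$, both theories are undecidable.

c) The last paragraph of the proof of Proposition \ref{memb} gives an injective homomorphism $\theta\colon B\to B_0$. Since $B_0\ne B$, the $2$-generated subgroups $S_i=\theta^i(B)$, $i\ge1$, form a strictly descending chain in $B_0$. Choose $g_j\in S_j\setminus S_{j+1}$. Solvability of (\ref{sys}) with $d=2$ is expressed by one existential formula whose free variables are the coefficients. By Theorem \ref{red}, for $h_1=\theta^i(x)$, $h_2=\theta^i(y)$, and $g=g_j$, this formula holds in $B(m,n)$ if and only if $i\le j$. The coefficients of the first two equations depend only on $i$, and that of the last equation only on $j$. Thus the formula has the order property, and $B(m,n)$ is unstable.
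\end{proof}

\begin{proof}[Proof of Theorem \ref{vf}]
Let again $S=\langle h_1,\ldots,h_d\rangle$ be as in Proposition \ref{memb}, and let $w_i\in F$ be a word representing $h_i$. Let $M$ be the permutation module over $\F$ whose basis is the set of right cosets of $S$ in $B$, and let $\delta\in M$ be the coset $S$. We denote by $V_0$ the finite subspace spanned by the elements $\delta w$, where $w$ ranges over all prefixes of $w_1,\ldots,w_d$. Let $G$ be the HNN extension of $V_0$ with stable letters $x,y$ and relations $v^s=vs$, where $s\in\{x,y\}$, the element $vs$ is computed in $M$, and both $v$ and $vs$ lie in $V_0$. As $V_0$ is finite, $G$ is finitely generated and virtually free.

The obvious homomorphism $G\to M\rtimes B$ factors through a homomorphism $\pi\colon G/G^n\to M\rtimes B$. In particular, $V_0$ embeds in $G/G^n$. We apply Proposition \ref{mod} to $G/G^n$, $V_0$, and the homomorphism $\sigma_0$ that sends $x,y$ to the stable letters. By part (c) we have $\delta\cdot h_i=\delta$ for all $i$. Hence $\delta\cdot g=\delta$ for every $g\in S$. If $g\in B\setminus S$, then $\pi(\delta\cdot g)=\delta g\ne\delta$ by Lemma \ref{equiv}. Thus the equality $\delta\cdot g=\delta$ holds in $G/G^n$ if and only if $g\in S$. By part (d), a word representing $\delta\cdot g$ is computable from a word representing $g$. Therefore the word problem in $G/G^n$ is undecidable.
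\end{proof}

\end{document}
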